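\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\swapnumbers
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\cat}{cat_{LS}}
\DeclareMathOperator{\syscat}{cat_{sys}}
\DeclareMathOperator{\stcat}{cat_{stsys}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\sysh}{sysh}
\DeclareMathOperator{\stsys}{stsys}
\DeclareMathOperator{\tsys}{tsys}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Tor}{Tor}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
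\def\cA{{\mathcal A}}
\def\cF{{\mathcal F}}
\def\cO{{\mathcal O}}
\def\cU{{\mathcal U}}
\def\MU{\underline{MU}}

\begin{document}

\title[Categorical covers, cup products, and systoles]
{Categorical covers, cup products, and systolic geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the systolic category of a closed manifold~$M$ is at most
its Lusternik--Schnirelmann category, as conjectured by M.~Katz. In
fact it is at most the integral Toomer invariant of the fundamental
class. This sharpens the bound $\frac12(\dim M+\cd(\pi_1M))$ of
Dranishnikov, Katz, and Rudyak. We also determine which products of
stable systoles bound the volume of an orientable manifold from below,
and deduce that the stable systolic category equals the rational
cup-length. For simply connected manifolds with torsion-free homology,
the systolic category itself equals the rational cup-length.
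\end{abstract}

\maketitle
\tableofcontents

\section{Systolic category versus LS category}

In 1983, M.~Gromov \cite{Gr} showed that the topology of a closed
manifold~$M$ can force its volume to dominate a product of systoles,
whatever the Riemannian metric. M.~Katz and Yu.~Rudyak \cite{KR1}
proposed to count the factors in the longest such product, and called
this number the systolic category $\syscat M$. It agrees with the
Lusternik--Schnirelmann (LS) category $\cat M$ in dimensions up to~$3$
\cite{KR1,KR2}. The general inequality $\syscat M\le\cat M$ is a
conjecture of Katz, see \cite[Section~1]{DR}.

A.~Dranishnikov, Katz, and Rudyak \cite{DKR} proved the bound
\begin{equation}\label{e:old}
\syscat M\le\tfrac12\bigl(\dim M+\cd(\pi_1M)\bigr)
\end{equation}
and used it to verify the conjecture for orientable $4$-manifolds.
Dranishnikov \cite{D} later showed that the right-hand side of
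\eqref{e:old} is also an upper bound for $\cat M$. To our knowledge the
conjecture itself has remained open.

Our main result proves it in a stronger form, involving the Toomer
invariant $e(M)$ of Definition~\ref{d:e}. Throughout, $M$ is a closed
connected smooth manifold of dimension $n\ge3$.

\begin{theorem}\label{t:main}
For every $M$, orientable or not,
\[
\syscat M\le e(M)\le\cat M .
\]
More precisely, there is a constant $C$ such that for each $t\ge1$ some
metric $g$ on $M$ satisfies
\[
\vol(M,g)\le Ct^{e(M)},\qquad \sys_k(M,g)\ge t/C\quad(1\le k\le n).
\]
\end{theorem}

In view of \cite{D}, this contains \eqref{e:old}. The improvement can
be arbitrarily large, and the theorem remains informative when
$\cd(\pi_1M)=\infty$.

The method also gives exact values. The \emph{type} of a partition
$n=k_1+\dots+k_d$ is the vector $(m_1,\dots,m_n)$, where $m_k$ is the
number of parts equal to~$k$. For orientable $M$, let
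$\Pi(M)\subset\R^n$ be the convex hull of the types of those partitions
for which there are classes $a_i\in H^{k_i}(M;\Q)$ with
$a_1\smile\dots\smile a_d\ne0$. We write $\cl_\Q M$ for the rational
cup-length.

\begin{theorem}\label{t:stable}
Let $M$ be orientable. A partition of $n$ is stably categorical for $M$
if and only if its type lies in $\Pi(M)$. In particular,
$\stcat M=\cl_\Q M$.
\end{theorem}

The equality $\stcat M=\cl_\Q M$ was proved by Dranishnikov and Rudyak
\cite{DR} in dimensions up to~$4$, and for simply connected manifolds in
dimensions up to~$7$. They expected it to fail in general. H.~Ryu
\cite{Ry} proved it for products of real homology spheres.
M.~Brunnbauer \cite{Bru} settled the case of partitions with equal
parts.

\begin{theorem}\label{t:free}
Let $M$ be simply connected, with $H_*(M;\Z)$ torsion-free. A partition
of $n$ is categorical for $M$ if and only if its type lies in $\Pi(M)$.
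In particular, $\syscat M=\cl_\Q M$.
\end{theorem}

We now define the invariants involved, following \cite{DKR,DR}. An
infimum over the empty set is $+\infty$.

\begin{definition}
Let $\sys_1(M,g)$ be the smaller of the stable systole $\stsys_1(M,g)$
and the least length of a noncontractible loop. For $k\ge2$, let
$\sys_k(M,g)$ be the infimum of $\stsys_k(M,g)$ and of the homology
systoles $\sysh_k(M',g;A)$, where $M'$ is any regular cover of $M$ and
$A$ is $\Z$ or $\Z_2$. A partition $n=k_1+\dots+k_d$ into positive
integers is \emph{categorical} if there is a constant $C$ with
\[
\sys_{k_1}(M,g)\cdots\sys_{k_d}(M,g)\le C\vol(M,g)
\]
for all metrics~$g$. The largest such $d$ is $\syscat M$. Using
$\stsys$ in place of $\sys$ defines \emph{stably categorical}
partitions and $\stcat M$.
\end{definition}

For a map $y\colon Y\to X$, let $\cat y$ be the least $m$ such that $Y$
is covered by $m+1$ open sets on each of which $y$ is null-homotopic.
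Thus $\cat M=\cat(\mathrm{id}_M)$. A homology class of $X$ is
\emph{carried} by $y$ if it lies in the image of $y_*$.

\begin{definition}\label{d:e}
Let $[M]$ be the fundamental class with coefficients in the orientation
system. We let $e(M)$ be the least value of $\cat y$ over all maps
$y\colon Y\to M$ of finite polyhedra that carry~$[M]$.
\end{definition}

This is the version, for the integral fundamental class, of the
invariant of G.~Toomer \cite{T}. The identity map shows that
$e(M)\le\cat M$.

Several of our tools come from earlier work. Pulling back metrics by
maps into lower-dimensional skeleta is due to I.~Babenko \cite{Bab}.
The proof of \eqref{e:old} stretches a metric along the classifying map
of the universal cover. Collapsing along a map to the nerve of a cover
occurs in the study of minimal volume entropy \cite{BS}. Maps to
products of spheres and their loop spaces were used in
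\cite{KS,Bru,DR}, and \cite{DR} rescales the factors separately. The
new observation is that stretching along a partition of unity of a
\emph{categorical} cover enlarges all the systoles at once.

Section~\ref{s:prel} contains the preliminaries. The stretching estimate
is proved in Section~\ref{s:stretch}, and it already implies Katz's
conjecture. Theorem~\ref{t:main} is proved in Section~\ref{s:class},
and Theorems~\ref{t:stable} and~\ref{t:free} in Section~\ref{s:cup}.
Examples are collected in Section~\ref{s:ex}.

\section{Systoles of a map}\label{s:prel}

If $\zeta$ is a Lipschitz map of a finite $k$-dimensional polyhedron to
$(M,g)$, then $\vol_k\zeta$ denotes the integral of its Jacobian. A
Lipschitz singular chain $\sum a_i\sigma_i$ has volume
$\sum|a_i|\vol_k\sigma_i$, where $|1|=1$ in $\Z_2$. The systole
$\sysh_k(M',g;A)$ is the infimum of the volumes of the $k$-cycles that
are nonzero in $H_k(M';A)$. The stable norm $\|\alpha\|$ of
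$\alpha\in H_k(M;\Z)$ is the infimum of the volumes of real cycles
representing its real image. Finally, $\stsys_k(M,g)$ is the infimum of
$\|\alpha\|$ over the classes of infinite order.

\begin{definition}
Let $u\colon M\to Z$ be a map. The \emph{twisted systole}
$\tsys_k(u,g)$ is the infimum of $\vol_k\zeta$ over all Lipschitz maps
$\zeta\colon P\to M$ of finite $k$-dimensional polyhedra such that
\[
(u\zeta)_*\colon H_k(P;(u\zeta)^*\cA)\to H_k(Z;\cA)
\]
is nonzero for some local system $\cA$ on $Z$. We let $\stsys_k(u,g)$
be the infimum of $\|\alpha\|$ over all $\alpha\in H_k(M;\Z)$ such that
$\langle u^*\xi,\alpha\rangle\ne0$ for some $\xi\in H^k(Z;\Z)$.
\end{definition}

Both numbers depend only on $g$ and the homotopy class of $u$.

\begin{lemma}\label{l:compare}
{\rm(a)} If $z$ is a $k$-cycle in $M$ over $\Z$ or $\Z_2$ and
$u_*[z]\ne0$, then the volume of $z$ is at least $\tsys_k(u,g)$.

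{\rm(b)} We have
$\sys_k(M,g)\ge\min\{\tsys_k(\mathrm{id}_M,g),\stsys_k(\mathrm{id}_M,g)\}$.
\end{lemma}

\begin{proof}
Let $p\colon M'\to M$ be any covering. Let $z=\sum a_i\sigma_i$ be a
$k$-cycle in $M'$ over $A=\Z$ or $\Z_2$, with distinct $\sigma_i$ and
nonzero $a_i$. The $\sigma_i$ and their faces span a finite subcomplex
$P$ of the singular complex, which is a polyhedron after subdivision.
The tautological map $\zeta'\colon P\to M'$ carries $[z]$, and
$\vol_k(p\zeta')$ is at most the volume of $z$. Taking $M'=M$
gives~(a).

Let $\cA$ be the local system on $M$ with stalks
$\bigoplus_{p^{-1}(x)}A$, so that $H_k(M;\cA)=H_k(M';A)$. The lift
$\zeta'$ singles out a constant subsystem $A$ of $(p\zeta')^*\cA$.
Hence $p\zeta'$ carries $[z]\in H_k(M;\cA)$, and
$\sysh_k(M',g;A)\ge\tsys_k(\mathrm{id}_M,g)$. A noncontractible loop
lifts to a homologically nontrivial loop in the cover associated with
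the cyclic subgroup it generates, so its length is at least
$\tsys_1(\mathrm{id}_M,g)$. Since
$\stsys_k(\mathrm{id}_M,g)=\stsys_k(M,g)$, part (b) follows.
\end{proof}

We need one lower bound for the volume, namely \cite[7.4.C]{Gr}; see
also \cite{BK}.

\begin{theorem}[M.~Gromov]\label{t:gromov}
Let $M$ be orientable and let $n=k_1+\dots+k_d$. If
$a_1\smile\dots\smile a_d\ne0$ for some $a_i\in H^{k_i}(M;\Q)$, then
the partition is stably categorical.
\end{theorem}

We also use the deformation theorem of \cite{FF} in the following form,
whose proof we recall.

\begin{lemma}[H.~Federer, W.~Fleming]\label{l:ff}
Let $Q$ be a finite union of closed cubes of the unit grid in $\R^L$.
Let $\zeta\colon P\to Q$ be a Lipschitz map of a finite $k$-dimensional
polyhedron. Then $\zeta$ is homotopic in $Q$ to a map into
$Q^{(k-1)}\cup S$, where $S$ is a union of at most $c\vol_k\zeta$ closed
$k$-faces of $Q$, and $c$ depends only on $L$ and $k$.
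\end{lemma}

\begin{proof}
Suppose the image lies in $Q^{(m)}$ with $m>k$, and let $\sigma$ be an
$m$-face. Almost every point $a$ of the concentric cube of half the size
lies off the compact image of $\zeta$. Radial projection from $a$ to
$\partial\sigma$ has local Lipschitz constant at most
$\mathrm{const}/|x-a|$ at $x$. Since $k<m$, the integral
$\int_\sigma|x-a|^{-k}\,da$ is bounded uniformly in $x$. By Fubini's
theorem, for a suitable $a$ the projection multiplies the volume of the
part of $\zeta$ over the interior of $\sigma$ by at most a dimensional
constant. Doing this in every $m$-face, for $m=L,\dots,k+1$, gives a
Lipschitz map into $Q^{(k)}$ of volume at most $c\vol_k\zeta$.

Let $S$ be the union of the $k$-faces entirely covered by this map. Each
of them contributes at least $1$ to its volume. Every other $k$-face has
an interior point off the image, and we project radially from that
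point.
\end{proof}

\section{Stretching along a partition of unity}\label{s:stretch}

In this section we fix the following data.
\begin{enumerate}
\item A compact polyhedron or compact smooth submanifold $K\subset\R^D$,
an open neighborhood $N$ of $K$, and a retraction $\rho\colon N\to K$.
\item A map $v\colon K\to Z$, and a finite family $\cU$ of open subsets
of $N$ that covers $K$, such that $v\rho$ is null-homotopic on each
$U\in\cU$.
\item Smooth functions $\phi_U\ge0$ on $\R^D$, compactly supported in
$U$, with $\sum\phi_U=1$ on $K$. We put $q=\#\cU$ and
$\Phi=(\phi_U)\colon\R^D\to\R^q$.
\item A smooth map $F\colon M\to\R^D$ with image in $K$.
\end{enumerate}

\begin{prop}\label{p:stretch}
There is a constant $C$, depending only on these data, with the
following property. If $t\ge1$ and $g$ is a metric on $M$ with
\begin{equation}\label{e:dom}
g\ge F^*\bigl(|dx|^2+t^2|d\Phi|^2\bigr),
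\end{equation}
then $\tsys_k(vF,g)\ge t/C$ and $\stsys_k(vF,g)\ge t/C$ for
$1\le k\le n$.
\end{prop}

\begin{proof}
We begin with the twisted systole. Let $\Lambda$ be a Lipschitz constant
for $\Phi$. Choose $s>0$ so that the closed $s$-neighborhood of $K$ lies
in $N$ and $(1+\Lambda)s\le1/(4q)$. Subdivide $\R^D\times\R^q$ by a grid
of cubes of diameter $s$. The grid does not depend on~$t$.

By \eqref{e:dom}, the map $E=(F,\,t\,\Phi F)\colon M\to\R^D\times\R^q$
is $1$-Lipschitz. Let $Q$ be the union of the closed cubes that meet
$E(M)$. Each $(x,y)\in Q$ is within distance $s$ of a point
$(x_0,t\Phi(x_0))$ with $x_0\in K$. Therefore $x\in N$ and
\begin{equation}\label{e:near}
|y/t-\Phi(x)|\le s/t+\Lambda s\le 1/(4q).
\end{equation}
Define $\bar v\colon Q\to Z$ by $\bar v(x,y)=v\rho(x)$. Then
$\bar vE=vF$.

We claim that $\bar v$ is null-homotopic on every subset $T\subset Q$ of
diameter at most $t/(4q)$. Take $(x,y)\in T$, with $x_0$ as above, and
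choose $U$ with $\phi_U(x_0)\ge1/q$. Then $y_U/t\ge3/(4q)$. Any
$(x',y')\in T$ thus has $y'_U/t\ge2/(4q)$, and so
$\phi_U(x')\ge1/(4q)$ by \eqref{e:near}. Hence $T$ projects into $U$,
which proves the claim.

Let $\zeta\colon P\to M$ be a Lipschitz map of a finite $k$-dimensional
polyhedron. By Lemma~\ref{l:ff}, rescaled to our grid, $E\zeta$ is
homotopic in $Q$ to a map into $Q^{(k-1)}\cup S$. Here $S$ consists of
at most $C_1\vol_k\zeta$ closed $k$-faces, with $C_1$ independent of $t$
and $g$. Each component of $S$ has diameter at most $sC_1\vol_k\zeta$.

Suppose that $\vol_k\zeta\le t/(4qsC_1)$. By the claim, $\bar v$ is
null-homotopic on each component of $S$. As $k\ge1$, it induces zero on
$H_k(S;\bar v^*\cA)$ for every local system $\cA$ on $Z$. The complexes
$S$ and $Q^{(k-1)}\cup S$ have the same $k$-cells and no cells of higher
dimension, so the inclusion induces an isomorphism on $H_k$. It follows
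that $vF\zeta=\bar vE\zeta$ induces zero on $H_k$ with coefficients in
$\cA$. Thus $\tsys_k(vF,g)\ge t/(4qsC_1)$.

We turn to the stable systole. The group $v^*H^k(Z;\Z)\subset H^k(K;\Z)$
is finitely generated. Fix finitely many generators, and represent their
pullbacks to $N$ by closed forms. Each such form $\omega$ is exact on
every $U\in\cU$, say $\omega|_U=d\eta_U$. Since $\sum\phi_UF=1$, the
form $F^*\omega$ is cohomologous to
\[
\omega'=F^*\omega-d\sum_UF^*(\phi_U\eta_U)
=-\sum_UF^*(d\phi_U\wedge\eta_U).
\]
By \eqref{e:dom}, we have $|F^*d\phi_U|_g\le1/t$ and $F$ is
$1$-Lipschitz. Also $\eta_U$ is bounded on the support of $\phi_U$. So
$\omega'$ has comass at most $C_2/t$, with $C_2$ independent of $t$
and~$g$.

If $\alpha\in H_k(M;\Z)$ pairs nontrivially with a class pulled back
from $H^k(Z;\Z)$, then one of the forms $\omega'$ has a nonzero integer
period on $\alpha$. Hence $1\le(C_2/t)\|\alpha\|$.
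\end{proof}

\begin{remark}
Katz's conjecture follows at once. Let $K=M$ be smoothly embedded in
$\R^D$, and let $v$ and $F$ be the identity. Let $\cU$ be the preimage
under $\rho$ of a cover by $\cat M+1$ open sets contractible in $M$.
Then $\Phi$ maps $M$ to a simplex of dimension $\cat M$, so the metric
$|dx|^2+t^2|d\Phi|^2$ on $M$ has volume $O(t^{\cat M})$. All its
systoles are at least $t/C$, by Proposition~\ref{p:stretch} and
Lemma~\ref{l:compare}.
\end{remark}

\section{Fundamental class and systolic category}\label{s:class}

Cells of dimension below $n$ carry no volume, so the multiplicity of the
cover matters only on a subcomplex carrying the fundamental class. The
next lemma makes this usable. It is a form of the Hopf trick; versions
of it appear in \cite{Bab,Bru,DR}.

\begin{lemma}\label{l:hopf}
Let $X$ be a connected CW complex with a subcomplex $Y$, and let
$f\colon M\to X$ be surjective on fundamental groups. Suppose that a
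local system $\cO$ on $X$ pulls back to the orientation system of $M$,
and that $f_*[M]\in H_n(X;\cO)$ is carried by $Y$. Then $f$ is homotopic
to a map into $X_0=Y\cup X^{(n-1)}$.
\end{lemma}

\begin{proof}
Since $n\ge3$, both $X$ and $X_0$ have the same fundamental group $\pi$.
The pair $(X,X_0)$ is $(n-1)$-connected, so
$R=\pi_n(X,X_0)\cong H_n(\widetilde X,\widetilde X_0)$ by the Hurewicz
theorem. Triangulate $M$ and make $f$ cellular. The only obstruction to
deforming $f$ into $X_0$ is the class $o\in H^n(M;f^*R)$ of the cochain
that assigns to each $n$-simplex its image in $R$.

Poincar\'e duality and the surjectivity of $f$ on $\pi_1$ give
\[
H^n(M;f^*R)\cong H_0(M;f^*(R\otimes\cO))\cong(R\otimes\cO)_\pi .
\]
The pair $(X,X_0)$ has no cells below dimension $n$, so $R$ is the
cokernel of the boundary map into $C_n(\widetilde X,\widetilde X_0)$. By
right exactness, the last group above is $H_n(X,X_0;\cO)$. Under these
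isomorphisms $o$ becomes the sum of the images of the locally oriented
$n$-simplices of $M$. This is the image of $f_*[M]$ in $H_n(X,X_0;\cO)$,
which is zero by hypothesis.
\end{proof}

We state the construction of metrics with several independent
parameters, as they will be needed in Section~\ref{s:cup}.

\begin{theorem}\label{t:metrics}
Let $X=X_1\times\dots\times X_r$ be a product of connected CW complexes.
Let $f=(f_1,\dots,f_r)\colon M\to X$ be surjective on fundamental
groups, and suppose that a local system $\cO$ on $X$ pulls back to the
orientation system of $M$. Let $y_\nu\colon Y_\nu\to X$ be a finite
nonempty family of maps of finite polyhedra such that $f_*[M]$ is a sum
of classes carried by the $y_\nu$. Put $m_{\nu j}=\cat(\pr_jy_\nu)$.

Then there is a constant $C$ such that for all $t_1,\dots,t_r\ge1$ some
metric $g$ on $M$ satisfies
\[
\vol(M,g)\le C\max_\nu\prod_{j=1}^rt_j^{m_{\nu j}}
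\]
and, for all $j$ and all $1\le k\le n$,
\[
\tsys_k(f_j,g)\ge t_j/C,\qquad\stsys_k(f_j,g)\ge t_j/C .
\]
\end{theorem}

\begin{proof}
\emph{Step 1: compression.} Let $Y$ be the disjoint union of the
$Y_\nu$. A simplicial mapping cylinder provides a simplicial complex
$X'$ containing $Y$ as a subcomplex, and a homotopy equivalence
$h\colon X'\to X$ with $h|_{Y_\nu}\simeq y_\nu$. Choose
$f'\colon M\to X'$ with $hf'\simeq f$. By Lemma~\ref{l:hopf} we may
assume that $f'$ maps into a finite subcomplex $K$ with
$Y\subset K\subset Y\cup(X')^{(n-1)}$. Every simplex of $K$ of dimension
at least $n$ then lies in some $Y_\nu$. Put $v_j=\pr_jh|_K$.

\emph{Step 2: smoothing.} Realize $K$ in $\R^D$ with the standard basis
vectors as vertices, and write $f'=(f'_1,\dots,f'_D)$. Let
$F=(\psi_1,\dots,\psi_D)$ be a smooth partition of unity on $M$ such
that the support of $\psi_i$ lies in $\{f'_i>0\}$. For $p\in M$, let
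$\sigma_p$ be the smallest closed simplex containing $f'(p)$. If
$f'_i(p)=0$, then $\psi_i$ vanishes near $p$. Hence
\begin{equation}\label{e:local}
F\text{ maps a neighborhood of }p\text{ into }\sigma_p .
\end{equation}
In particular $F(M)\subset K$, and $F$ is linearly homotopic to $f'$ in
$K$. Thus $v_jF\simeq f_j$.

\emph{Step 3: covers.} Choose an open neighborhood $N$ of $K$ with a
retraction $\rho\colon N\to K$. Choose disjoint open neighborhoods
$O_\nu\subset N$ of the $Y_\nu$ with retractions
$\rho_\nu\colon O_\nu\to Y_\nu$. We take them so small that the segment
from $x$ to $\rho_\nu(x)$ always lies in $N$.

Fix $j$. Cover each $Y_\nu$ by $m_{\nu j}+1$ relatively open sets on
which $v_j$ is null-homotopic. Then $v_j\rho$ is null-homotopic on their
preimages under $\rho_\nu$. Let $\cU_j$ consist of these preimages, for
all $\nu$, together with finitely many open balls in $N\setminus Y$ that
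cover $K\setminus\bigcup O_\nu$. Choose a partition of unity $\Phi_j$
for $\cU_j$ as in Section~\ref{s:stretch}. At most $m_{\nu j}+1$ members
of $\cU_j$ meet $Y_\nu$, so
\begin{equation}\label{e:rank}
\Phi_j(Y_\nu)\text{ lies in an affine subspace of dimension }m_{\nu j}.
\end{equation}

\emph{Step 4: the metric.} Let $G$ be the pullback of the Euclidean
metric by
\[
(F,\ t_1\Phi_1F,\ \dots,\ t_r\Phi_rF).
\]
It is a smooth positive semidefinite form on $M$. Fix a metric $g_0$ on
$M$. By the Cauchy--Binet formula, the squared volume density of $G$
relative to $g_0$ at $p$ is the sum of the squares of the $n\times n$
minors of the differential of this map, written in a $g_0$-orthonormal
frame.

If $\dim\sigma_p<n$, all these minors vanish by \eqref{e:local}.
Otherwise $\sigma_p\subset Y_\nu$ for some $\nu$, and $\Phi_jF$ has rank
at most $m_{\nu j}$ at $p$ by \eqref{e:local} and \eqref{e:rank}. A
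nonzero minor then uses at most $m_{\nu j}$ rows from the block
$t_j\Phi_jF$. The differentials of $F$ and $\Phi_jF$ are bounded and
$t_j\ge1$, so each minor is at most a fixed multiple of
$\prod_jt_j^{m_{\nu j}}$. This gives the required bound for $\vol(M,G)$.

Put $g=G+\delta g_0$, where $\delta>0$ depends on the $t_j$ and is so
small that $\vol(M,g)\le\vol(M,G)+1$. For each $j$, the metric $g$
satisfies \eqref{e:dom} with $\Phi=\Phi_j$ and $t=t_j$. The systolic
bounds follow from Proposition~\ref{p:stretch} applied to $v_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Apply Theorem~\ref{t:metrics} with $r=1$, $X=M$, $f=\mathrm{id}_M$, and
a single map $y$ of category $e(M)$ carrying $[M]$. By
Lemma~\ref{l:compare}(b), the resulting metrics satisfy the stated
estimates. A categorical partition with $d$ parts therefore yields
$t^d\le\mathrm{const}\cdot t^{e(M)}$ for all $t\ge1$, whence
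$d\le e(M)$.
\end{proof}

\section{Cup products and the list of systolic inequalities}\label{s:cup}

We now map $M$ to a product of spaces whose homology is torsion-free and
in which category is measured by rational cup products. Let $\MU_k$ be
the $k$-th space of the $\Omega$-spectrum of complex cobordism. For
$k\ge1$ it is a $(k-1)$-connected infinite loop space of finite type. It
represents the functor $MU^k$, and $\Omega\MU_{k+1}\simeq\MU_k$. We use
the following result of \cite[Section~3]{W}; see also \cite{RW}.

\begin{theorem}[W.~S.~Wilson]\label{t:wilson}
Let $k\ge1$. The Pontryagin ring $H_*(\MU_k;\Z)$ is a polynomial algebra
over $\Z$ on generators of even degree if $k$ is even, and an exterior
algebra over $\Z$ on generators of odd degree if $k$ is odd.
\end{theorem}

Put $W_1=S^1$ and $W_k=\MU_k$ for $k\ge2$. Let $\iota_k\in H^k(W_k;\Z)$
be the canonical generator.

\begin{lemma}\label{l:basis}
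The group $H_*(W_k;\Z)$ is free. It has a homogeneous basis whose
elements $\beta$ can be assigned integers $\ell(\beta)\ge0$ so that:
\begin{enumerate}
\item $\beta$ is carried by a map of category at most $\ell(\beta)$ from
a finite polyhedron;
\item the element $\beta^*$ of the dual basis of $H^*(W_k;\Q)$ is a
linear combination of products of $\ell(\beta)$ homogeneous classes,
each of degree at least $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
This is clear for $k=1$. Let $k\ge2$, and write $W=W_k\simeq B\Gamma$,
where $\Gamma$ is a topological group modeling
$\Omega W\simeq\MU_{k-1}$. Let $B_c\Gamma\subset B\Gamma$ be the $c$-th
stage of Milnor's construction \cite{Mi}. It is covered by $c+1$ open
sets over which the universal bundle is trivial, so its inclusion has
category at most $c$. Let $\cF_c$ be the image of $H_*(B_c\Gamma;\Z)$ in
$H_*(W;\Z)$. Every class in $\cF_c$ is carried by a map of category at
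most $c$ from a finite polyhedron.

Since $H_*(\Gamma;\Z)$ is free, the spectral sequence of this filtration
has
\[
E^2_{c,*}=\Tor^{H_*(\Gamma;\Z)}_{c,*}(\Z,\Z),\qquad
E^\infty_{c,*}=\cF_c/\cF_{c-1},
\]
see \cite{RS,T}. Let $x_i$ be the generators of $H_*(\Gamma;\Z)$ given
by Theorem~\ref{t:wilson}. Then $E^2$ is an exterior or a divided power
algebra on classes of filtration $1$ and total degree $\deg x_i+1$. In
particular it is free abelian. The rank of $E^2_{c,*}$ in a given total
degree is the number of monomials of length $c$ and of that degree in
the free graded-commutative algebra on generators of degrees
$\deg x_i+1$.

Over $\Q$, this free algebra is isomorphic to $H^*(W;\Q)$, because $W$
is rationally a product of Eilenberg--MacLane spaces with loop space
$\Gamma$. So in each total degree the rank of $E^2$ equals the Betti
number of $W$. A first nonzero differential would take values in a free
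group and lower the rank. Hence $E^2=E^\infty$, and each
$\cF_c/\cF_{c-1}$ is free.

Let $I\subset H^*(W;\Q)$ be the ideal of elements of positive degree. A
map of category at most $c$ kills $I^{c+1}$, so $I^{c+1}$ annihilates
$\cF_c$. By the count above, in each degree the rank of $\cF_c$ equals
the codimension of $I^{c+1}$. Therefore $I^{c+1}$ is the whole
annihilator of $\cF_c$.

Choose a homogeneous basis of $H_*(W;\Z)$ that contains a basis of each
$\cF_c$, and let $\ell(\beta)$ be the least $c$ with $\beta\in\cF_c$.
Then (1) holds. The class $\beta^*$ annihilates $\cF_{\ell(\beta)-1}$,
so it lies in $I^{\ell(\beta)}$. This gives (2), since $W$ is
$(k-1)$-connected.
\end{proof}

\begin{prop}\label{p:weights}
Let $M$ be orientable, let $0<w_1\le\dots\le w_n$, and put
$\mu=\max\{w\cdot m: m\in\Pi(M)\}$. There is a constant $C$ such that
for each $t\ge1$ some metric $g$ on $M$ satisfies
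\[
\vol(M,g)\le Ct^\mu,\qquad\stsys_k(M,g)\ge t^{w_k}/C\quad(1\le k\le n).
\]
If $M$ is simply connected with torsion-free homology, one can arrange
that also $\sys_k(M,g)\ge t^{w_k}/C$ for all $k$.
\end{prop}

\begin{proof}
The differentials of the Atiyah--Hirzebruch spectral sequence for
$MU^*(M)$ vanish rationally, and $\pi_*MU$ is torsion-free. Hence the
image of $MU^k(M)\to H^k(M;\Z)$ has finite index, and it is the whole
group if $M$ has torsion-free homology. We can therefore choose maps
$f_j\colon M\to W_{k_j}$, for $j=1,\dots,r$, such that the classes
$a_j=f_j^*\iota_{k_j}$ form a basis of $H^{>0}(M;\Q)$, and those of
degree one form a basis of $H^1(M;\Z)$. In the torsion-free case we take
the $a_j$ to be a basis of $H^{>0}(M;\Z)$. The map
\[
f=(f_1,\dots,f_r)\colon M\to W_{k_1}\times\dots\times W_{k_r}
\]
is surjective on fundamental groups.

By Lemma~\ref{l:basis} and the K\"unneth formula, $f_*[M]$ is a finite
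integral combination of classes $\beta_1\times\dots\times\beta_r$, with
coefficients
\[
\pm\bigl\langle f_1^*\beta_1^*\smile\dots\smile f_r^*\beta_r^*,\,
[M]\bigr\rangle .
\]
Consider a term with nonzero coefficient. By Lemma~\ref{l:basis}(1), it
is carried by a product of maps, the $j$-th of which has category at
most $\ell(\beta_j)$. By Lemma~\ref{l:basis}(2), there is a nonzero
product in $H^n(M;\Q)$ made up of $\ell(\beta_j)$ factors of degree at
least $k_j$ for each $j$. The type of this product lies in $\Pi(M)$.
Since the weights are nondecreasing, we get
\[
\sum_j\ell(\beta_j)\,w_{k_j}\le\mu .
\]
Theorem~\ref{t:metrics} with $t_j=t^{w_{k_j}}$ now gives a metric $g$ of
volume at most $Ct^\mu$.

A class of infinite order in $H_k(M;\Z)$ pairs nontrivially with some
$a_j$ of degree $k$. So its stable norm is at least
$\stsys_k(f_j,g)\ge t^{w_k}/C$.

Finally, let $M$ be simply connected with torsion-free homology. It has
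no noncontractible loops and no nontrivial covers. For $A=\Z$ or $\Z_2$
we have $H_k(M;A)=H_k(M;\Z)\otimes A$. A nonzero class in this group
thus has a nonzero $A$-valued pairing with some $a_j$ of degree $k$, and
is not killed by $f_j$. By Lemma~\ref{l:compare}(a), every cycle
representing it has volume at least $\tsys_k(f_j,g)\ge t^{w_k}/C$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:stable} and~\ref{t:free}]
Let $m$ be the type of a partition of $n$. Suppose first that
$m\in\Pi(M)$. Write $m=\sum\theta_im^{(i)}$, where $\theta_i>0$,
$\sum\theta_i=1$, and the $m^{(i)}$ are types of nonzero products.
Raise the corresponding inequalities of Theorem~\ref{t:gromov} to the
powers $\theta_i$ and multiply them. This shows that the partition is
stably categorical. It is then also categorical, as
$\sys_k\le\stsys_k$.

Suppose now that $m\notin\Pi(M)$. Choose $w\in\R^n$ with
\[
w\cdot m>\mu=\max\{w\cdot m':m'\in\Pi(M)\}.
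\]
Both $m$ and $\Pi(M)$ lie in the hyperplane $\sum km_k=n$. So adding a
multiple of $(1,2,\dots,n)$ to $w$ preserves this inequality, and we may
assume that $0<w_1\le\dots\le w_n$. The metrics of
Proposition~\ref{p:weights} then satisfy
\[
\frac{\prod_{k:\,m_k>0}\stsys_k(M,g)^{m_k}}{\vol(M,g)}
\ge\mathrm{const}\cdot t^{\,w\cdot m-\mu}\longrightarrow\infty .
\]
Under the hypotheses of Theorem~\ref{t:free}, the same holds with $\sys$
in place of $\stsys$.

It remains to count factors. The number of parts is the linear function
$\sum m_k$ of the type, so its maximum on $\Pi(M)$ is attained at the
type of a nonzero product. By Poincar\'e duality, this maximum is
$\cl_\Q M$.
\end{proof}

\section{Systolic category, LS category, and cup-length}\label{s:ex}

\begin{remark}
For $M=SU(m)$, the bound \eqref{e:old} is $(m^2-1)/2$, while
Theorem~\ref{t:free} gives the exact value $\syscat SU(m)=m-1$.
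\end{remark}

\begin{cor}
If $M'\to M$ is a degree one map of closed oriented manifolds, then
$\syscat M\le\cat M'$.
\end{cor}

\begin{proof}
The map carries $[M]$ and has category at most $\cat M'$. Hence
$e(M)\le\cat M'$, and Theorem~\ref{t:main} applies.
\end{proof}

An example with $\syscat M=2<3=\cat M$ is given in \cite{KR1}. The
difference can in fact be arbitrarily large.

\begin{cor}
For every $p\ge1$ there is a simply connected manifold $M$ of dimension
$7p$ with $\syscat M=2p$ and $\cat M=3p$.
\end{cor}

\begin{proof}
Let $M_0$ be the total space of the pullback of the Hopf bundle
$S^7\to S^4$ by a degree one map $S^2\times S^2\to S^4$. It is simply
connected. By the Gysin sequence, its integral cohomology is
$\Z,\Z^2,\Z^2,\Z$ in degrees $0,2,5,7$, and zero otherwise. So
$\cl_\Q M_0=2$, and $M=M_0^p$ has $\syscat M=2p$ by
Theorem~\ref{t:free}.

The minimal model of $M_0$ has generators $a,b$ of degree $2$ and three
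generators of degree $3$, with differentials $a^2$, $b^2$, $ab$. All its
monomials of degree $7$ have length $3$. The top class of $M$ is
therefore represented by a cocycle of word length $3p$, which forces
$\cat M\ge3p$ \cite[Section~29]{FHT}. On the other hand, $\cat M_0\le3$
because $M_0$ is simply connected of dimension $7$, and the product
inequality gives $\cat M\le3p$ \cite{CLOT}.
\end{proof}

\begin{remark}
The convex hull in Theorem~\ref{t:stable} cannot be omitted. Let
\[
M=(S^2\times S^2\times S^4\times S^4)\,\#\,
(S^3\times S^3\times S^3\times S^3).
\]
The type of $2+3+3+4$ is the midpoint of the types of $2+2+4+4$ and
$3+3+3+3$. So this partition is stably categorical, and it has
$\cl_\Q M=4$ parts. Yet every product of a class of degree $2$ with a
class of degree $3$ vanishes. This answers in the negative the question
in the closing remark of \cite{DR}.
\end{remark}

In the presence of torsion or of a fundamental group, we do not
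determine $\syscat M$ in general. In particular, the following question
from \cite{DKR} is not decided here.

\begin{question}
Is there an orientable $4$-manifold with $\syscat M=2$ and $\cat M=3$?
\end{question}

\end{document}
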